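# Vacuum spacetimes that geometrize 3-manifolds with a nontrivial torus decomposition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be any closed 3-manifold obtained by gluing orientable finite-volume hyperbolic manifolds along their cusps. We construct a smooth, future geodesically complete solution of the Einstein vacuum equations with Cauchy surface $M$. Its rescaled constant mean curvature slices converge to the hyperbolic pieces, separated by collapsing torus necks. This solves a problem posed by Anderson.

## 1. Introduction

Fischer–Moncrief [FM] and Anderson [A] proposed that an expanding vacuum spacetime should display the Thurston decomposition of its Cauchy surface. After rescaling, the constant mean curvature (CMC) slices should converge on hyperbolic pieces and collapse elsewhere. Anderson asked for a solution in which two cusped hyperbolic manifolds separate through a thin torus neck (see the end of [A], and [BR]).

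The best previous results are the following.

- Anderson [A], Reiris [R] and Lott [L] describe the long-time limit *assuming* global existence and scale-invariant curvature bounds.
- Solutions exist when the slices are entirely hyperbolic (Andersson–Moncrief [AM]) or collapse entirely (for example [CM], [Ri]).
- Reiris [R] found a $T^2$-symmetric model for the neck, the *double cusp*. He used it to build sequences of initial data sets with the expected limit, which are not shown to lie in one spacetime.
- Bellati–Reiris [BR] proved stability of the double cusp within $T^2$-symmetry, as a first step towards Anderson's problem.

To my knowledge, no vacuum solution with both a hyperbolic and a collapsing part was known.

Let $(H,\gamma)$ be a complete, noncompact, orientable hyperbolic 3-manifold of finite volume, possibly disconnected. Let $z$ be the height function in its cusps. Let $M$ be a closed connected manifold obtained by truncating the cusps and gluing the boundary tori in pairs by arbitrary diffeomorphisms.

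**Theorem.** *There is a smooth globally hyperbolic spacetime $(\mathcal M,g)$ with $\operatorname{Ric}(g)=0$ and Cauchy surface $M$ that has the following properties.*

1. *It is future causally geodesically complete.*
2. *Its future end is foliated by Cauchy surfaces $\Sigma_\tau$, $\tau\ge\tau_0$, expanding with constant mean curvature $3/\tau$. On $\Sigma_\tau$ we have $|\nabla^k\mathrm{Rm}|\le C_k\tau^{-2-k}$ for all $k$, in the norm defined by the unit normal.*
3. *For each $Z>0$ and all large $\tau$ there are embeddings $\iota_\tau:\{z\le Z\}\subset H\to\Sigma_\tau$ with $\tau^{-2}\iota_\tau^*g\to\gamma$ smoothly. The rest of $\Sigma_\tau$ consists of one neck $T^2\times I$ for each glued pair. There the metric induced by $\tau^{-2}g$ has bounded curvature, volume at most $Ce^{-2Z}$ and injectivity radius at most $Ce^{-Z}$. In particular $\tau^{-3}\operatorname{Vol}(\Sigma_\tau)\to\operatorname{Vol}(H)$.*
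4. *On each neck, $g$ approaches a double cusp at a polynomial rate in $\tau$, in the sense of (6.1).*

By Perelman's work [KL], the limit $\operatorname{Vol}(H)$ is the topological lower bound of [FM] for the reduced volume. The theorem is an existence result. It does not assert stability, and it does not cover Seifert fibred pieces.

**Method.** Our scheme resembles the one that Ding, Xin and Yin [DXY] use for short pulses. Seen from a hyperbolic piece, a cusp is a thin layer along a null hypersurface of a flat spacetime, and the neck is a pulse of size one in that layer. As in [DXY], there are three steps.

- Inside the layer we use the true optical functions. The wave equation then contains only null forms. The remaining self-interaction goes into a transport equation for the inverse foliation density, which here is essentially $e^N$.
- The pulse leaves a small trace on the edge of the layer, and outside the layer the problem is perturbative.
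- An iteration raises the order of smallness.

No estimate from [DXY] is used. The new difficulty is that the trace returns: it is reflected by the hyperbolic piece and crosses the necks infinitely often. We describe the reflection in the spirit of Lax–Phillips [LP] and sum the echoes in §4. The final step, solving backwards from an approximate solution, is a standard device (compare [DHR]).

## 2. The model

**Hyperbolic pieces.** Write each cusp as $(-1,\infty)\times\mathbb T$ with $\gamma=dz^2+e^{-2z}q$, where $q$ is a flat metric on the torus $\mathbb T$. Choose the origins of $z$ so that all these tori have equal area, and extend $z$ smoothly to $H$, negative elsewhere. Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Without an argument, $\chi$ means $\chi(z)$.

The metric $g_H=e^{2s}(-ds^2+\gamma)$ on $\mathbb R\times H$ is flat. In a cusp,
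$$g_H=-dU\,dv+v^2q,\qquad U=e^{s+z},\quad v=e^{s-z}.$$

**Necks.** Consider a glued pair of cusps, labelled $+$ and $-$. After an isotopy the gluing map is affine. Then $q_\pm$ are two points in the space of invariant metrics $w$ on $\mathbb T$ of fixed area. With $|dw|^2=\frac12\operatorname{tr}\big((w^{-1}dw)^2\big)$, this space is the hyperbolic plane. We use Fermi coordinates $(w^1,w^2)\in\mathbb R^2$, in which
$$|dw|^2=\cosh^2(w^2)\,(dw^1)^2+(dw^2)^2,\qquad q_+=0,\quad q_-=\tfrac{\pi c}2\mathbf e,\quad \mathbf e=(1,0),\quad c\ge0 .$$
For $u,v>0$ put
$$r=\sqrt{u^2+v^2},\qquad \rho=uv/r\approx\min(u,v),\qquad p=2+c^2/4,\qquad D_u=u\partial_u,\quad D_v=v\partial_v .$$
Gowdy's equations [Go] say that
$$-\rho\,e^{N}du\,dv+r^2w(u,v)\tag{2.1}$$
is a vacuum metric if and only if
$$\nabla_{D_u}D_vw+\frac{v^2}{r^2}D_uw+\frac{u^2}{r^2}D_vw=0,\tag{2.2}$$
$$D_uN=\frac{r^2}{4u^2}|D_uw|^2,\qquad D_vN=\frac{r^2}{4v^2}|D_vw|^2 .\tag{2.3}$$
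Equation (2.2) implies that (2.3) is integrable. The double cusp $g_{\rm dc}$ is the solution
$$w_{\rm dc}=c\arctan(u/v)\,\mathbf e,\qquad e^{N_{\rm dc}}=p\rho^{p-2}.$$
With $e^{2t_{\rm dc}}=\rho^pr$, it reads $g_{\rm dc}=-pe^{2t_{\rm dc}}\frac{du}u\frac{dv}v+r^2w_{\rm dc}$.

The *neck* is $\{u^p>v,\ v^p>u\}\times\mathbb T$. We attach its $+$ end to $\mathbb R\times\{z<2\}$ over the *collar* $0<z<2$ by setting $U=u^p$. This defines $s$, $z$ and $g_H$ on the whole half $u\le v$. Every definition and statement for the $+$ end has a mirror image at the $-$ end, obtained by exchanging $u$ and $v$, centring the Fermi coordinates at $q_-$, and replacing $\mathbf e$ by $-\mathbf e$.

Set
$$t=s+\chi\,(t_{\rm dc}-s),\qquad g_{\rm mod}=g_H+\chi\,(g_{\rm dc}-g_H).$$
The region where $t$ is large is a manifold $\mathcal M\cong(t_0,\infty)\times M$. On a neck, $\rho^p\gtrsim e^t$.

**Notation.** Let $\vartheta^a$ be linear coordinates on $\mathbb T$. We use the frame $\partial_s,\partial_z,e^z\partial_{\vartheta^a}$ in cusps, the frame $D_u,D_v,r^{-1}e^t\partial_{\vartheta^a}$ in necks, and $\partial_s$ with a fixed finite atlas on the compact part of $H$. These frames are uniformly equivalent, with all derivatives, where $u\le v$.

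The notation $T=O(f)$ means that the frame components of $T$ *and all their frame derivatives* are bounded by constant multiples of $f$. For functions of one positive variable $x$ we use $D=x\partial_x$. Unless stated otherwise, estimates are for large time or large argument.

Thus $e^{-2t}g_{\rm mod}$ and its inverse are $O(1)$. On the collars, $t-s$ and $e^{-2s}(g_{\rm mod}-g_H)$ are $O(e^{-s/2})$. We often use that $(D-k)y=O(x^m)$ has a solution $y=O(x^m)$ if $m\ne k$.

Finally, fix $\nu\in(0,\frac12)$ and put $\delta=\frac12-\nu$. We take $\nu$ so close to $\frac12$ that $\nu>1/p$ for all necks with $c>0$, and $\delta<1/p$ for all necks.

## 3. Linear theory on the hyperbolic pieces

We use two classes of tensors on $\mathbb R\times H$:

- $T\in\mathcal R^j$ if $T=O(e^{-js-nz})$ for every $n$;
- $T\in\mathcal W^j$ if $\|\partial_s^l\nabla^kT(s)\|_{L^2(H)}\le C_{k,l}e^{-js}$ for all $k,l$.

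A bar denotes the average over $\mathbb T$ in a cusp. We identify $\phi\in\mathbb R^2$ with a tangent vector at $q$, that is, with a trace-free symmetric tensor on $\mathbb T$, and write $[\phi]=e^{-2z}\phi$.

Let $Lh$ be the linearized Einstein tensor of $g_H+e^{2s}h$. Put $K\xi=e^{-2s}\mathcal L_\xi g_H$ and $\operatorname{Div}=e^{2s}\operatorname{div}_{g_H}$. Then $LK=0$ and $\operatorname{Div}L=0$. We record the standard formulas, with a prime for $\partial_s$.

For $f=\varrho\,ds^2+2J\,ds+\Pi$ with $J$ and $\Pi$ spatial,
$$\operatorname{Div}f=(-\varrho'-\varrho+\operatorname{div}J-\operatorname{tr}\Pi)\,ds+(-J'-2J+\operatorname{div}\Pi).\tag{3.1}$$

Let $\mathcal DX$ be the trace-free part of $\frac12\mathcal L_X\gamma$, and put
$$h(\psi,X)=-2\big(\psi'-\tfrac13\operatorname{div}X\big)ds^2+2X^\flat ds+2\psi\gamma .$$
This perturbation changes the shape operator of the slices by $-e^{-s}\mathcal DX$. The Gauss and Codazzi equations therefore give
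$$Lh(\psi,X)(\partial_s,\cdot)=2(3-\Delta)\psi\,ds+\mathcal D^*\mathcal DX .\tag{3.2}$$
The trace-free spatial part of $Lh(\psi,0)$ is that of $-\nabla^2(\psi'+\psi)$.

Call a symmetric spatial tensor *TT* if it is trace-free and divergence-free. For such $\theta$, and in particular for $\theta=[\phi(s,z)/v]$,
$$L\theta=\tfrac12e^{-s}(\partial_s^2+P)(e^s\theta),\quad P=\nabla^*\nabla-3,\qquad L[\phi/v]=\tfrac1{2v}[\phi_{ss}-\phi_{zz}].\tag{3.3}$$

Lastly, a $\mathbb T$-invariant trace-free tensor $\sigma$ satisfies, in frame components,
$$\operatorname{div}\sigma=(\partial_z-3)\,\sigma(\partial_z,\cdot).\tag{3.4}$$

**Lemma 1.**

(a) *If $T\in\mathcal W^j$, then $T=O(e^{z-js})$ and $T-\chi\bar T\in\mathcal R^j$.*

(b) *The operators $3-\Delta$ and $\mathcal D^*\mathcal D$ are invertible on $\mathcal W^j$.*

(c) *Let $f\in\mathcal W^j$ be TT. Suppose that $j>1$, or that $j<1$ and the bounds hold for all $s\in\mathbb R$. Then $L\theta=f$ has a TT solution $\theta\in\mathcal W^j$. In each cusp, $\bar\theta=[\phi/v]$ with $\phi=O(e^{(1-j)s})$.*

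*Proof.* (a) A unit ball in $\mathbb H^3$ at height $z$ covers each point of $H$ at most $Ce^{2z}$ times. Sobolev's inequality on this ball gives $T=O(e^{z-js})$. Each derivative $\partial_{\vartheta^a}$ gains a factor $e^{-z}$, so Poincaré's inequality on $\mathbb T$ gives the second claim.

(b) Interior elliptic estimates on unit balls of $\mathbb H^3$, integrated over centres in a fundamental domain, give the global $L^2$ elliptic estimates on $H$. Both operators are coercive, the second because
$$\|\mathcal DX\|^2=\tfrac12\|\nabla X\|^2+\tfrac16\|\operatorname{div}X\|^2+\|X\|^2 .$$

(c) On trace-free tensors $P$ is self-adjoint. It is nonnegative by Koiso's identity
$$\langle P\theta,\theta\rangle=\tfrac12\|\nabla_i\theta_{jk}-\nabla_j\theta_{ik}\|^2+\|\operatorname{div}\theta\|^2 .$$
Define
$$e^s\theta(s)=2\int_{\pm\infty}^s\frac{\sin((s-\sigma)\sqrt P)}{\sqrt P}\,e^\sigma f(\sigma)\,d\sigma ,\tag{3.5}$$
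with $+\infty$ if $j>1$ and $-\infty$ if $j<1$. The kernel has norm at most $|s-\sigma|$ and commutes with $P$, so $\theta\in\mathcal W^j$.

We have $\operatorname{div}P=(\nabla^*\nabla+1)\operatorname{div}$. Hence $e^s\operatorname{div}\theta$ solves a homogeneous wave equation with a conserved positive energy. That energy tends to zero at $\pm\infty$, so $\operatorname{div}\theta=0$. By (3.4), $\bar\theta(\partial_z,\cdot)$ is proportional to $e^{3z}$, and so it vanishes by (a). ∎

The next lemma solves away an error at the cost of emitting a wave in each cusp.

**Lemma 2.** *Let $j>1$, and let $f\in\mathcal R^j$ be a symmetric tensor with $\operatorname{Div}f\in\mathcal R^{j+1/2}$. There are $k\in\mathcal R^j$ and, for each cusp, a function $B(U)=O(U^{1-j})$ such that*
$$L\big(k+\chi[B(U)/v]\big)-f\in\mathcal R^{j+1/4}.$$

*Proof.* Choose $j_1\in[j+\frac14,j+\frac12]$ with $j_1\ne2$. Integrating (3.1) in $s$, we change first $J$ and then $\varrho$ by elements of $\mathcal R^{j_1}$ so that $\operatorname{Div}f=0$.

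By (3.2) and Lemma 1(b), there are $\psi,X\in\mathcal W^j$ with $(f-Lh(\psi,X))(\partial_s,\cdot)=0$. We average these equations in a cusp, and write $\equiv$ for equality modulo $\mathcal R^j$.

The first equation gives $(\partial_z-3)(\partial_z+1)\bar\psi\equiv0$. The second, with (3.4) and the bound $O(e^{z-js})$, gives $\mathcal D\bar X(\partial_z,\cdot)\equiv0$. In coordinates this says $(\partial_z+1)\bar X^z\equiv0$ and $\partial_z\bar X^a\equiv0$. Therefore
$$\psi\equiv a(s)e^{-z},\qquad X\equiv b(s)e^{-z}\partial_z+X_0^a(s)\partial_{\vartheta^a},$$
with $a,b,X_0=O(e^{-js})$.

This tail is pure gauge. Direct computation gives
$$h\big(ae^{-z},\,be^{-z}\partial_z+X_0\big)=K\xi,\qquad \xi=e^{-z}\big(y\,\partial_s+(y-a)\partial_z\big)+Y^a\partial_{\vartheta^a},\tag{3.6}$$
whenever $y'+y=a'+b$ and $Y'=X_0$. We can take $y,Y=O(e^{-js})$. Then $k_1=h(\psi,X)-K(\chi\xi)$ lies in $\mathcal R^j$.

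The tensor $f-Lk_1\in\mathcal R^j$ is spatial and has vanishing $\operatorname{Div}$, so it is TT by (3.1). Let $\theta$ and $\phi$ be given by Lemma 1(c) for this source. Then $\phi_{ss}-\phi_{zz}\in\mathcal R^{j-1}$. Integrating from infinity along $\partial_s+\partial_z$ gives $\omega:=\phi_s-\phi_z\in\mathcal R^{j-1}$. Cut $\omega$ off for small $s$ and put
$$\phi_1(s,z)=\int_0^\infty\omega(s-\sigma,z+\sigma)\,d\sigma\in\mathcal R^{j-1}.$$
Then $(\partial_s-\partial_z)(\phi-\phi_1)=0$ for large $s$, so $\phi-\phi_1=B(U)$. Evaluating at $z=0$ gives $B=O(U^{1-j})$. Take $k=k_1+\theta-\chi[B/v]$. ∎

Necks with $c=0$ produce one further term. Put
$$m=e^{3z-s}\big(\tfrac12ds^2-\tfrac12dz^2+e^{-2z}q\big)$$
in the cusps attached to such necks, and $m=0$ in the others.

**Lemma 3.** *There is $k_0\in\mathcal R^{1-\nu}$ with $L(\chi m+k_0)=0$. Moreover $Lm=0$.*

*Proof.* Since $(3-\Delta)e^{3z}=0$, Lemma 1 gives a function $\psi$ on $H$ with $(3-\Delta)\psi=0$, whose nonconstant torus modes decay faster than every exponential. Its average is $e^{3z}+a_0e^{-z}$ in the cusps with $c=0$ and $a_0e^{-z}$ in the others, where $a_0$ is a constant depending on the cusp.

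Let $h=h(\frac14e^{-s}\psi,0)=\frac12e^{-s}\psi\,(ds^2+\gamma)$. By (3.2), the sentence following it, and (3.1), we have $Lh=0$. In the cusps with $c=0$,
$$m=\tfrac12e^{3z-s}(ds^2+\gamma)+K\xi_0,\qquad \xi_0=\tfrac1{16}e^{3z-s}(\partial_s-3\partial_z).$$
Set $\xi_0=0$ in the other cusps. By (3.6), the $a_0$ part of $h$ equals $K\xi$ with $y=O(se^{-s})$. Take $k_0=h+K(\chi\xi_0-\chi\xi)-\chi m$. Averaging gives $Lm=0$. ∎

Let $\mathcal Y$ be the space of families $A$ of functions $(0,\infty)\to\mathbb R^2$, one for each cusp, such that $\|D^kA\|<\infty$ for all $k$. Here
$$\|A\|^2=\sum_{\rm cusps}\int_0^\infty\big(|A|^2+|DA|^2\big)x^{-2\nu}\frac{dx}x .$$
Note that $|A(x)|\le C\|A\|x^\nu$.

**Lemma 4 (reflection).** *There is a linear map $S:\mathcal Y\to\mathcal Y$, commuting with $D$ and bounded for $\|\cdot\|$, with the following property. For each $A\in\mathcal Y$ there is a TT tensor $\theta$ with*
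$$L\theta=0,\qquad \bar\theta=\big[(A(U)+SA(v))/v\big],\qquad \theta-\chi\bar\theta\in\mathcal R^{1-\nu}.$$

*Proof.* Put $\theta=\chi[A(U)/v]+\theta_1$, where $\theta_1$ is the solution (3.5), with $j=1-\nu$, of
$$L\theta_1=\tfrac1{2v}[\chi_{zz}A+2\chi_zDA].$$
By Young's inequality, $e^{(1-\nu)s}(\theta_1,\partial_s\theta_1)$ has norm at most $C\|A\|$ in $L^2(\mathbb R\times H)$.

Write $\bar\theta_1=[\phi/v]$. For $z\ge1$, the function $\phi_s+\phi_z$ is constant on the lines $s+z=\text{const}$ and tends to zero as $s\to-\infty$. So $\phi$ is a function of $v$ there, which we call $SA$. The formula for $\bar\theta$ extends to the whole cusp by (3.3). Restricting the $L^2$ bound to $1\le z\le2$ gives $\|SA\|\le C\|A\|$. The construction commutes with $\partial_s$. ∎

## 4. Summing the echoes

Write $w=w_{\rm dc}+\varphi/r$. Then (2.2) becomes
$$(D_uD_v+V)\varphi=Q(\varphi),\qquad V=(\rho/r)^2\operatorname{diag}(1,1+c^2).\tag{4.1}$$
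Here $Q(\varphi)/r$ is a smooth function of $\rho/r$, $\varphi/r$ and $D(\varphi/r)$, vanishing to second order in the last two.

In the variables $x=u^2$, $y=v^2$, each component of $D_uD_v+V$ is a multiple of $\partial_x\partial_y+\kappa/(x+y)^2$ with $\kappa\ge\frac14$. The classical Riemann function of this operator is the Legendre function
$$P_{-1/2+i\sqrt{\kappa-1/4}}\Big(1+\frac{2(x-x')(y-y')}{(x+y)(x'+y')}\Big).$$
At causally related points its argument is at least $1$, so its modulus is at most $1$. Thus the retarded and advanced Green operators of $D_uD_v+V$ are dominated by $\int_0^u\!\int_0^v$ and $\int_u^\infty\!\int_v^\infty$. All such integrals use the measure $du\,dv/(uv)$.

Let $G\in\mathcal Y$, with components $G_\pm$ at the two ends of a neck. Since $\int_0^\infty|V|r^\nu\,dv/v=Cu^\nu$, the retarded operator gives a solution on $(0,\infty)^2$ of
$$\varphi_1=G_+(v)+G_-(u)-\int_0^u\!\!\int_0^vV\varphi_1,\qquad|\varphi_1|\le C\|G\|r^\nu .$$
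Differentiating this equation repeatedly yields
$$\varphi_1=O(r^\nu),\qquad D_u\varphi_1=O(u^\nu),\qquad D_v\varphi_1=O(v^\nu).\tag{4.2}$$
The wave leaving through the $+$ end is
$$F(u)=G_-(u)-\int_0^u\!\!\int_0^\infty V\varphi_1 .$$
Indeed, for $u\le v$,
$$\varphi_1=F(u)+G_+(v)+O(u^2v^{\nu-2}).\tag{4.3}$$

This wave also displaces the null foliation, as §5 will show. To account for that, let $a=O(u^\nu)$ be the unique such solution on $(0,\infty)$ of
$$2(D-1)(D+p-1)a=-c\,D\langle F,\mathbf e\rangle,$$
and put $E_1=F+ca\,\mathbf e$. Since $c^2=4(p-2)$,
$$2(D+1)(D+1-p)a=-c\,D\langle E_1,\mathbf e\rangle .\tag{4.4}$$
Write $\mathcal NG$ for the family of the functions $E_1$ over all ends. The map $\mathcal N$ is linear and commutes with $D$, and
$$|E_1-G_-|+|D(E_1-G_-)|\le C\|G\|u^\nu .\tag{4.5}$$

**Proposition 5.** *There is $A\in\mathcal Y$ such that, with $G=SA$ and $E_1=\mathcal NG$, we have $A(u^p)=cu\,\mathbf e+E_1(u)$ for large $u$ at every end.*

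*Proof.* We solve
$$A(U)=\chi\big(\log(U/\Lambda)\big)\Big(cU^{1/p}\mathbf e+(\mathcal NSA)(U^{1/p})\Big).$$
The inhomogeneous term lies in $\mathcal Y$ because $c=0$ or $1/p<\nu$. Since $p\ge2$, Lemma 4 and (4.5) show that the linear term has norm at most $C\Lambda^{-\nu/2}\|A\|$. Fix $\Lambda$ so that $C\Lambda^{-\nu/2}\le\frac12$. Then the Picard iterates $A_n$ converge.

Because $D$ commutes with $\mathcal NS$,
$$\|D^kA_{n+1}\|\le\tfrac12\|D^kA_n\|+C_k\Big(1+\sum_{i<k}\|D^iA_n\|\Big).$$
So the iterates are bounded in every norm, and the limit lies in $\mathcal Y$. ∎

From now on $A$, $G$, $\varphi_1$, $F$, $a$ and $E_1$ are fixed.

## 5. Exact necks

*End data* at an end of a neck are functions $E(u)\in\mathbb R^2$ and $\alpha(u)\in\mathbb R$ of large $u$ such that
$$D(D-p)\alpha^2=-\tfrac12|DE|^2,\qquad \alpha=u+O(u^\nu),\qquad \Phi:=E\circ\alpha^{-1}-cu\,\mathbf e-F=O(u^{-\delta}).\tag{5.1}$$
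In this section and the next, a prime marks a second choice of data.

**Lemma 6.**

(a) *There are end data with $E=cu\,\mathbf e+E_1$.*

(b) *Let $(E,\alpha)$ be end data, and let $E'-E=O(u^{-\mu})$ with $\mu\ge\delta$, $\mu\ne1$. Then there are end data $(E',\alpha')$ such that $\alpha'-\alpha$ and $\Phi'-\Phi$ are $O(u^{-\mu})$.*

*Proof.* (a) Put $\alpha^2=u^2+2ua+a_2$, where $a_2=O(u^{2\nu})$ solves $D(D-p)a_2=-\frac12|DE_1|^2$. The differential equation in (5.1) follows from (4.4). Also $\alpha=u+a+O(u^{2\nu-1})$, so
$$\Phi(\alpha)=c(u+a-\alpha)\mathbf e+F(u)-F(\alpha)=O(u^{2\nu-1})=O(u^{-2\delta}).$$

(b) The right side of the differential equation changes by $O(u^{1-\mu})$, and $1-\mu\notin\{0,p\}$. So we can take $\alpha'^2-\alpha^2=O(u^{1-\mu})$. The bounds follow. ∎

**Proposition 7.** *End data at both ends of a neck determine a vacuum metric $g_E$ on the neck, for large $t$, with the following properties.*

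(a) *$e^{-2t}(g_E-g_{\rm dc})=O(\rho^{-1/2})$.*

(b) *For $u\le v/2$ we have $e^{-2s}(g_E-g_H)=O(e^{2z-s/2})$. On the collar,*
$$e^{-2s}(g_E-g_H)=\big[(E(u)+G_+(v))/v\big]+m+O(e^{-(1+\delta/2)s}).$$

(c) *Suppose the data at both ends are changed as in Lemma 6(b). Then $e^{-2t}(g_{E'}-g_E)=O(\rho^{-\mu})$, and for $u\le v/2$,*
$$e^{-2s}(g_{E'}-g_E)=\big[(E'-E)(u)/v\big]+O\big(u^{-\mu}v^{-1}(u/v)^{\delta/2}\big).$$

*Proof.* **Step 1: a Goursat problem for $w$.** Let $\mathcal I=\int_u^\infty\!\int_v^\infty$, and let $\mathcal J$ be the advanced Green operator of $D_uD_v+V$. For $\mu\ge\delta$ we claim that
$$|f|\le\rho^{-\mu}(\rho/r)^\delta\quad\Longrightarrow\quad|\mathcal If|+|D\mathcal If|\le C_\mu\rho^{-\mu}(\rho/r)^{\delta/2}.\tag{5.2}$$
To see this, write the bound on $f$ as $r^{-\delta/2}\cdot\rho^{\delta/2-\mu}(\rho/r)^{\delta/2}$. The first factor decreases in $u$ and $v$. The integral of the second over a future quadrant or a future characteristic ray is at most $C\rho^{\delta/2-\mu}$.

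Since $|\mathcal Jf|\le\mathcal I|f|$ and $\mathcal Jf=\mathcal I(f-V\mathcal Jf)$, the bound (5.2) also holds for $\mathcal J$. It extends to higher derivatives because $D$ commutes with $\mathcal I$.

Put $\Psi=\Phi_+(u)+\Phi_-(v)$. On the quadrant $u,v\ge\Lambda$ we solve
$$\varphi_2=\Psi+\mathcal J\big(Q(\varphi_1+\varphi_2)-V\Psi\big).$$
On arguments of size $r^\nu$ in $C^1$, both $Q$ and its Lipschitz constant are at most $Cr^{-2\delta}\le C\Lambda^{-\delta}\rho^{-\delta}(\rho/r)^\delta$. For large $\Lambda$, the right side is therefore a contraction on a ball for the norm $\sup\rho^\delta(|\varphi_2|+|D\varphi_2|)$.

Differentiate the iteration $k$ times. The top derivatives of the previous iterate appear linearly, with a factor $C\Lambda^{-\delta}$ independent of $k$, and the other terms are bounded by induction on $k$. Thus
$$\varphi_2=\Psi+O\big(\rho^{-\delta}(\rho/r)^{\delta/2}\big).\tag{5.3}$$
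The same argument for the difference of two iterations, with weight $\rho^\mu$ and a larger $\Lambda$, gives
$$\varphi_2'-\varphi_2=\Psi'-\Psi+O\big(\rho^{-\mu}(\rho/r)^{\delta/2}\big).\tag{5.4}$$

The map $w=w_{\rm dc}+(\varphi_1+\varphi_2)/r$ solves (2.2). Put $\mathcal F=E\circ\alpha^{-1}$. By (4.3) and (5.3), for $u\le v$,
$$w=\frac{\mathcal F(u)+G_+(v)}v+O\big(u^3v^{-3}+u^2v^{\nu-3}+u^{-\delta/2}v^{-1-\delta/2}\big).\tag{5.5}$$

**Step 2: the function $N$.** By (4.2) and (5.3), $rD_uw=c\rho\,\mathbf e+O(u^\nu)$. So (2.3) reads
$$D_u(N-N_{\rm dc})=O(u^{\nu-1}),\qquad D_v(N-N_{\rm dc})=O(v^{\nu-1}).$$
Integrate this closed form from infinity along rays through the origin. This gives a solution with
$$N-N_{\rm dc}=O(\rho^{\nu-1}),\qquad N'-N=O(\rho^{-1-\mu}).\tag{5.6}$$
For $u\le v$ we have $D_vw=O(cu/v+v^{\nu-1})$. Hence $N_\infty(u)=\lim_{v\to\infty}N$ exists, and
$$N-N_\infty=-\int_v^\infty D_vN\,\frac{dv}v=O(c^2u^2v^{-2}+v^{2\nu-2}),\qquad DN_\infty=\frac{|D\mathcal F|^2}{4u^2}.\tag{5.7}$$

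**Step 3: relabelling the null foliation.** We claim that
$$\alpha\,e^{N_\infty(\alpha)}D\alpha=pu^p .\tag{5.8}$$
The ratio of the two sides tends to $1$ as $u\to\infty$, by (5.1) and (5.6). By (5.7) and (5.1), $D$ of its logarithm is
$$\frac{|DE|^2}{2D(\alpha^2)}+\frac{D^2(\alpha^2)}{D(\alpha^2)}-p=0 .$$
This proves (5.8).

Let $g_E$ be the pullback of the vacuum metric (2.1) by
$$\Theta(u,v)=\Big(u+\chi(2-\tfrac{2u}v)(\alpha_+(u)-u),\ \ v+\chi(2-\tfrac{2v}u)(\alpha_-(v)-v)\Big).$$
In logarithmic coordinates, $\Theta-\mathrm{id}=O(\rho^{\nu-1})$ and $\Theta'-\Theta=O(\rho^{-1-\mu})$. Together with (4.2), (5.3), (5.4) and (5.6), this proves (a) and the first claim of (c).

For $u\le v/2$, (5.8) gives
$$g_E=-\frac v{\hat r}\,e^{(N-N_\infty)(\alpha,v)}\,dU\,dv+\hat r^2w(\alpha,v),\qquad \alpha=\alpha(u),\quad\hat r^2=\alpha^2+v^2 .\tag{5.9}$$
So $e^{-2s}(g_E-g_H)=O(u/v+v^{\nu-1})=O(e^{2z-s/2})$.

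On the collar, $v\approx e^s$ and $u\approx e^{s/p}$. The remainder in (5.5) is then $O(e^{-(1+\delta/2)s})$. Terms quadratic in $w$, and $N-N_\infty$, are $O(e^{-(1+2\delta)s})$. If $c>0$, so is $\alpha^2/v^2$. If $c=0$, then $\alpha^2/v^2=e^{3z-s}+O(e^{-5s/4})$, and expanding $\hat r$ in (5.9) produces $m$. This proves (b).

For the second claim of (c), put $\epsilon=u^{-\mu}v^{-1}(u/v)^{\delta/2}$. At fixed argument, (5.4) shows that $N-N_\infty$ and the remainder in (5.5) change by $O(\epsilon)$. Both quantities are $O((u/v)^{1+\delta/2})$, and so is $\alpha^2/v^2$. Since $\log\alpha'-\log\alpha=O(u^{-1-\mu})$, replacing $\alpha$ by $\alpha'$ changes all three by $O(\epsilon)$. The leading term $\mathcal F(\alpha)/v$ changes by exactly $(E'-E)/v$. Inserting this in (5.9) finishes the proof. ∎

## 6. The vacuum metric

Put $\zeta=\chi(s/5-z)$. Multiplication by $\zeta$ changes an element of $\mathcal R^j$ by an element of $\bigcap_i\mathcal R^i$. On the part of the support of $\zeta$ in a neck we have $u\le v/2$ and $e^{2z-s/2}\le e^{-s/10}$.

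Call a metric on $\mathcal M$ *admissible* if it has the form
$$g=g_H+\chi(g_E-g_H)+e^{2s}\zeta h,\qquad h\in\mathcal R^{1/2},$$
for some end data. Its Einstein tensor is supported in $\{z\le s/5\}$, so we regard it as a tensor on $\mathbb R\times H$. On that set,
$$e^{-2s}(g-g_H)=O(e^{2z-s/2}).$$

**Lemma 8.** *There is an admissible metric with $\operatorname{Ein}(g)\in\mathcal R^{1+\delta/2}$.*

*Proof.* Take the end data of Lemma 6(a). Take $h=\theta-\chi\bar\theta+k_0\in\mathcal R^{1-\nu}$, with $\theta$ from Lemma 4 and $k_0$ from Lemma 3.

For $z<2$, Propositions 5 and 7(b) give
$$e^{-2s}(g-g_H)=\theta+\chi m+k_0+O(e^{-(1+\delta/2)s}).$$
The main term is annihilated by $L$. Its quadratic contribution is $O(e^{-2(1-\nu)s})=O(e^{-(1+2\delta)s})$.

For $z\ge1$, we have $\operatorname{Ein}(g_E)=0$ and $Lh=0$. Apart from cutoff errors, each remaining term is the product of a factor in $\mathcal R^{1-\nu}$ and a factor $O(e^{2z-s/2})$. Such terms lie in $\mathcal R^{1+\delta}$. ∎

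**Lemma 9.** *Let $j\ge1+\delta/2$, with $j\ne1+1/p$ for all necks. Let $g$ be admissible with $\operatorname{Ein}(g)\in\mathcal R^j$. Then there is an admissible $g'$ with*
$$\operatorname{Ein}(g')\in\mathcal R^{j+\delta/4},\qquad e^{-2t}(g'-g)=O(e^{-(j-1)t}).$$

*Proof.* Let $f=-\operatorname{Ein}(g)$. The Bianchi identity for $g$ gives $\operatorname{Div}f\in\mathcal R^{j+1/2}$. Take $k$ and $B$ from Lemma 2, and put
$$h'=h+k,\qquad E'(u)=E(u)+B(u^p).$$
Lemma 6(b) applies with $\mu=p(j-1)\ge\delta$. Since $\rho^p\gtrsim e^t$, Proposition 7(c) gives the bound on $g'-g$.

For $z<2$, Proposition 7(c) and $u/v\lesssim e^{-s/2}$ give
$$e^{-2s}(g'-g)=k+\chi[B(U)/v]+O(e^{-(j+\delta/4)s}).$$
Hence $\operatorname{Ein}(g')=\operatorname{Ein}(g)+f+O(e^{-(j+\delta/4)s})$ there, as required.

For $z\ge1$, we have $L[B(U)/v]=0$, so $Lk-f\in\mathcal R^{j+1/4}$. Both $g_E$ and $g_{E'}$ are vacuum, so
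$$\operatorname{Ein}(g_{E'}+e^{2s}\zeta h)-\operatorname{Ein}(g_E+e^{2s}\zeta h)$$
is a mixed second difference. It is bounded by products of derivatives of $h\in\mathcal R^{1/2}$ and of $e^{-2s}(g_{E'}-g_E)=O(e^{z-js})$, so it lies in $\mathcal R^{j+1/2}$. Adding $e^{2s}\zeta k$ then changes the Einstein tensor by $Lk$ modulo $\mathcal R^{j+1/2}$. ∎

Choose an increasing sequence $j_n\to\infty$ with $j_0=1+\delta/2$ and $j_{n+1}\le j_n+\delta/4$, avoiding the values $1+1/p$. Lemmas 8 and 9 give metrics $g_n$ with $\operatorname{Ein}(g_n)\in\mathcal R^{j_n}$. Form the Borel sum
$$g_*=g_0+\sum_n\chi(t-T_n)(g_{n+1}-g_n),$$
with $T_n\to\infty$ sufficiently fast. Then $e^{-2t}(g_*-g_n)=O(e^{-(j_n-1)t})$ for every $n$. Hence $\operatorname{Ric}(g_*)=O(e^{-\beta t})$ for every $\beta$.

**Removing the last error.** For $g=g_*+e^{2t}h$, let
$$W^\lambda=g^{ab}\big(\Gamma^\lambda_{ab}(g)-\Gamma^\lambda_{ab}(g_*)\big).$$
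The reduced equation $\operatorname{Ric}(g)=\frac12\mathcal L_Wg$ is a quasilinear wave system for $h$. Its principal metric is $e^{-2t}g_*+h$, its coefficients are $O(1)$, and its source is $\operatorname{Ric}(g_*)$. We solve it backwards from zero data at $t=T$.

Let $\mathcal E_k(t)$ be the $L^2$ norm of all frame derivatives of $h$ of order at most $k$, on the level set of $t$ with the volume form induced by $e^{-2t}g_{\rm mod}$. Let $k\ge5$. As long as $\|h\|_{C^{k-2}}$ stays below a small fixed constant, the standard energy estimate gives
$$\mathcal E_k(t)\le C_{k,\beta}\Big(e^{C_k(T-t)-\beta T}+\int_t^Te^{C_k(\sigma-t)-\beta\sigma}d\sigma\Big)\le C'_{k,\beta}\,e^{-\beta t}\qquad(\beta>C_k).$$
This uses only pointwise bounds on the coefficients, so the collapse of the tori does not affect it.

The rescaled tori have area $\gtrsim e^{-2t}$. As in Lemma 1(a), it follows that $\|h\|_{C^{k-2}}\le C_ke^t\mathcal E_k$. So the bootstrap closes on $[t_k,T]$, with $t_k$ independent of $T$.

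The case $k=5$ gives existence on $[t_5,T]$. Persistence of regularity gives bounds independent of $T$ on each compact slab $[t_5,t_k]$. A subsequence therefore converges smoothly as $T\to\infty$ to a solution with $h=O(e^{-\beta t})$ for every $\beta$.

By the Bianchi identity, $\Box_gW+\operatorname{Ric}(W)=0$. The energy of $W$ at time $t$ is thus at most $Ce^{C(\sigma-t)}$ times its energy at any time $\sigma>t$. Since $W$ decays faster than every exponential, $W=0$.

We have obtained a smooth vacuum metric $g$ for large $t$, with
$$e^{-2t}(g-g_{\rm mod})=O(e^{-\varepsilon t}),\qquad \varepsilon=\frac1{2\max p}.\tag{6.1}$$
The function $t$ has timelike gradient and compact level sets, so $g$ is globally hyperbolic. Estimate (6.1) is assertion 4 of the theorem.

## 7. Completeness and the CMC foliation

**Lemma 10.** *For large $t$, we have $\nabla^2t(\xi,\xi)\le0$ for every $g$-causal vector $\xi$. The level sets of $t$ have mean curvature between $\frac12e^{-t}$ and $Ce^{-t}$.*

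*Proof.* By (6.1), it suffices to prove uniformly strict inequalities for $g_H$ and $g_{\rm dc}$. For $g_H$, we have $\nabla^2s=-(ds^2+\gamma)$, and the mean curvature is $3e^{-s}$.

For $g_{\rm dc}$, put $x=\log u$, $y=\log v$, $\lambda=u^2/r^2$ and $\Omega^2=pe^{2t}$. Then $g_{\rm dc}=-\Omega^2dx\,dy+r^2w_{\rm dc}$. The function $2t=p(x+y)-(p-1)\log r$ is concave in $(x,y)$, with
$$\ell_1:=2t_x=1+(p-1)(1-\lambda),\qquad \ell_2:=2t_y=1+(p-1)\lambda .$$
We have $\Gamma^x_{xx}=\ell_1$ and $\Gamma^y_{yy}=\ell_2$. The torus part of $2\nabla^2t$ is $-\Omega^{-2}(\ell_2\partial_x+\ell_1\partial_y)(r^2w_{\rm dc})$. The torus part of a causal vector has squared length at most $\Omega^2\xi^x\xi^y$. Therefore
$$2\nabla^2t(\xi,\xi)\le-(\ell_1\xi^x)^2-(\ell_2\xi^y)^2+c\sqrt{\lambda(1-\lambda)}\,|\ell_1-\ell_2|\,\xi^x\xi^y .$$
By symmetry assume $\lambda\le\frac12$. Then $|\ell_1-\ell_2|\le\ell_1$ and $c\sqrt\lambda=2\sqrt{(p-2)\lambda}\le\ell_2$. So the right side is at most $-\frac12\big((\xi^x)^2+(\xi^y)^2\big)$. This is uniformly negative on causal vectors of unit frame norm.

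The unit normal is $\Omega^{-1}(\omega\partial_x+\omega^{-1}\partial_y)$ with $\omega=\sqrt{\ell_2/\ell_1}$. The function $\omega$ increases in $x$ and decreases in $y$. So the mean curvature is
$$\frac{\partial_x(\Omega r^2\omega)+\partial_y(\Omega r^2/\omega)}{\Omega^2r^2}\ \ge\ \frac{\sqrt{\ell_1\ell_2}}{\Omega}\ \ge\ e^{-t},$$
because $\ell_1\ell_2\ge p$. It is also at most $Ce^{-t}$. ∎

Along a future inextendible causal geodesic, $t$ tends to infinity and is eventually a concave function of the affine parameter. The parameter is therefore unbounded. This proves assertion 1.

We now use three known facts about globally hyperbolic vacuum spacetimes with compact Cauchy surfaces.

- **Existence** ([Ge], [B]). If one spacelike Cauchy surface has mean curvature greater than $\mathsf H$, and a later one has mean curvature less than $\mathsf H$, then a smooth Cauchy surface of constant mean curvature $\mathsf H$ lies between them.
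- **Foliation** ([MT], [Ge]). For $\mathsf H\neq0$ this surface is unique. The surfaces with $\mathsf H$ in an interval of positive values form a smooth foliation of the region between them.
- **Gradient estimate** ([B, §3]). For a closed CMC surface in a slab of a time function, the angle between its normal and that of the level sets is bounded. The bound depends only on $\mathsf H$, the height of the slab, and pointwise bounds for the lapse, its inverse, the second fundamental form of the level sets, and their derivatives.

By Lemma 10, the level sets $t=\log\tau\pm C$ are barriers for $\mathsf H=3/\tau$ when $C$ is large. So $\Sigma_\tau$ exists for large $\tau$ and satisfies $|t-\log\tau|\le C$. These surfaces foliate the future end.

Apply the gradient estimate to $\tau^{-2}g$. By (6.1), the surfaces $\Sigma_\tau$ are uniformly spacelike. The mean curvature equation is then uniformly elliptic, and interior estimates on local covers bound all derivatives of the surfaces uniformly. Together with (6.1), this proves assertion 2 and the curvature bound in assertion 3.

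Over any compact part of $H$, the surface $\Sigma_\tau$ is a graph $s=\log\tau+\phi_\tau$ for large $\tau$. We take these graphs as the embeddings $\iota_\tau$. Any subsequential limit $\phi$ of $\phi_\tau$ is bounded on $H$ with all its derivatives. Its graph is uniformly spacelike and has mean curvature $3$ for $g_H$.

Lift $\phi$ to $\mathbb H^3$, recentre along a maximizing sequence and pass to a limit, so that the supremum is attained. Comparison with the tangent level set of $s$ gives $3\le3e^{-\sup\phi}$. In the same way $3\ge3e^{-\inf\phi}$. Hence $\phi=0$, and $\tau^{-2}\iota_\tau^*g\to\gamma$ smoothly on compact sets.

On each half of a neck, the tori have diameter comparable to $e^{-z}$ and area comparable to $e^{-2z}$ in the metric $\tau^{-2}g$. Since $\Sigma_\tau$ is uniformly spacelike, its part with $z\ge Z$ has injectivity radius at most $Ce^{-Z}$ and volume at most $Ce^{-2Z}$. Letting $\tau\to\infty$ and then $Z\to\infty$ gives $\tau^{-3}\operatorname{Vol}(\Sigma_\tau)\to\operatorname{Vol}(H)$. This proves assertion 3 and completes the proof of the theorem. ∎
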